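# Exponentially many families of rational curves

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction

1. Recollections on spaces of maps
2. The main theorems
3. Proof of Theorem 2.1.2: curves over Lattès maps
4. Proof of Theorem 2.2.2: the fourfold
5. Proof of Theorem 2.3.2: from many equations to one

References

## Introduction

We disprove Batyrev's conjecture that the number of families of rational curves grows polynomially with the degree. The growth can be exponential, both for free curves on a rational surface and for arbitrary rational curves on a smooth Fano variety.

### 0.1. Where could many families come from?

**0.1.1.** Let $X$ be a smooth complex projective variety, and let $\operatorname{Mor}(X)$ be the scheme of morphisms $\mathbb P^1\to X$.

Batyrev's heuristic for Manin's conjecture over function fields counts points on such a scheme one irreducible component at a time, so it depends on there being few components. His conjecture to this effect appears in the literature in two forms.

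**(Free)** *Let $X$ be uniruled and let $L$ be a big and nef $\mathbb Q$-divisor. For a nef curve class $\alpha$, let $h(\alpha)$ be the number of components of $\operatorname{Mor}(X,\alpha)$ that generically parametrize free curves. Then there is a polynomial $P$ with $h(\alpha)\le P(L\cdot\alpha)$ for all $\alpha$.*

**(Fano)** *Let $X$ be Fano. Then the number of all components of $\operatorname{Mor}(X)$ of anticanonical degree at most $d$ is bounded by a polynomial in $d$.*

The first form is [LT, Conjecture 5.1]. The second is the form in which the conjecture is proved for threefolds in [BLRT, Theorem 1.1].

**0.1.2.** There is a natural source of exponentially many families. Let $S\to\mathbb P^1$ be a conic bundle with a fibre made of two lines. Let $\phi:\mathbb P^1\to\mathbb P^1$ have degree $N$ and be unramified over that fibre.

A lift of $\phi$ to $S$ chooses one of the two lines at each of $N$ points. Choices at distinct points are independent, so the lifts fall into $2^N$ families. The numerical class of a lift remembers only how many times each line was chosen.

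**0.1.3.** As a rule, these families merge once $\phi$ is allowed to move, because monodromy permutes the $N$ points. We therefore prevent $\phi$ from moving.

We give $S$ four fibres that contain a component of multiplicity two. We then choose the class of the curve so that these fibres use up all the ramification of $\phi$. Lattès maps provide such $\phi$ in arbitrarily large degree.

### 0.2. What do we prove?

**0.2.1.** Our first result, Theorem 2.1.2, carries out this plan on a rational surface of Picard rank $11$. It produces classes of degree $O(N)$ containing at least $2^N/(N+1)$ families of very free curves. Hence (Free) is false in every dimension $\ge2$.

**0.2.2.** Our second result, Theorem 2.2.2, is that (Fano) is false in every dimension $\ge4$. Thus the theorem of [BLRT] extends to no higher dimension.

The proof has three steps. We make the above curves rigid, deform them to a general blow-up of the plane, and place the resulting surface in the discriminant of a Fano conic bundle.

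**0.2.3.** The classes used on this fourfold are not nef, and one might hope to save (Fano) by restricting to nef classes. Our third result, Theorem 2.2.3, rules this out. There is an absolute constant $c$ such that (Fano) fails for some smooth hypersurface of degree $k$ in $\mathbb P^n$ whenever
$$n/2+c\le k\le n.$$

We deduce this from Theorem 2.3.2, which transplants the rational curves of an arbitrary projective scheme to a smooth Fano hypersurface.

In all three cases the growth is exponential. By Lemma 1.1.2, no faster growth is possible.

### 0.3. Earlier work, and what remains open

**0.3.1.** Lehmann and Tanimoto [LT, Theorem 1.4] bound by a polynomial the number of those components that contain a chain of free curves of bounded degree. They also show that the number of components in one class can grow quadratically [LT, Sect. 5.1]. We know of no earlier example of superpolynomial growth in either setting.

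The components are well understood for del Pezzo surfaces [Te], Fano threefolds [BLRT], [BJ], general hypersurfaces with $k\le n-2$ [RY], and all smooth hypersurfaces of very low degree [BV].

**0.3.2.** Several of our tools are borrowed. Lattès maps are classical, see [Mi]. Double fibres were used to constrain rational points in [CSS]. The Fano conic bundle of Sect. 4.3 is an instance of a construction of Casagrande and Druel [CD], and the family of iterated blow-ups in Sect. 4.2 is Kleiman's [Kl].

Section 5 elaborates on the well-known fact that a large linear subspace of a hypersurface carries families of curves of excess dimension.

**0.3.3.** We do not settle the statement common to the two forms, namely the polynomial bound for *free* curves on a *Fano* (or weak Fano) variety. Our surface is not weak Fano, and our curves on Fano varieties lie in a proper subvariety.

For the same reasons, the examples do not contradict the Movable Bend-and-Break conjecture or Geometric Manin's conjecture, as stated in [Ta].

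### 0.4. Plan of the paper

Section 1 recalls some facts on spaces of maps. Section 2 states the theorems and reduces the hypersurface case to Theorem 2.3.2. Section 3 constructs the surface, and Section 4 the fourfold. Section 5 proves Theorem 2.3.2 and can be read independently of Sections 3 and 4.

### 0.5. Notation

**0.5.1.** The ground field is $\mathbb C$. "Component" means irreducible component. We write $P_d$ for the space of binary forms of degree $d$ in the variables $\sigma,\tau$.

**0.5.2.** For $f:\mathbb P^1\to X$ and a line bundle $L$, we set $L\cdot f=\deg f^*L$. We write $\operatorname{Mor}(X,\alpha)$ for the scheme of maps of numerical class $\alpha$. When an ample $L$ is fixed, $\operatorname{Mor}_d(X)$ is the scheme of maps with $L\cdot f=d$.

**0.5.3.** An *immersion* is a map whose derivative vanishes nowhere; it need not be injective. A map to a smooth variety is *free* if $f^*T_X$ is globally generated, and *very free* if $f^*T_X$ is ample.

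## 1. Recollections on spaces of maps

This section fixes the meaning of exponential growth and recalls the deformation theory that we need.

### 1.1. Counting components

**1.1.1.** Let $X$ be a projective scheme with an ample line bundle $L$. Let $\nu_X(d)$ be the number of components of $\bigsqcup_{e\le d}\operatorname{Mor}_e(X)$.

We say that $X$ has *exponential growth* if there is $\lambda>1$ such that $\nu_X(d)\ge\lambda^d$ for all large $d$. This does not depend on $L$, since the degrees defined by two ample bundles are bounded by multiples of each other.

**Lemma 1.1.2.** *For every $X$ there is $C$ such that $\nu_X(d)\le C^d$ for all $d\ge1$.*

*Proof.* We may assume that $L$ embeds $X$ in $\mathbb P^n$, with image cut out by $r$ forms of degree $k$. Then $\operatorname{Mor}_e(X)$ is open in the subscheme of $\mathbb P(P_e^{n+1})$ cut out by $r(ke+1)$ forms of degree $k$.

The number of components of an intersection of hypersurfaces is at most the product of their degrees [Fu, Example 12.3.1]. So $\operatorname{Mor}_e(X)$ has at most $k^{r(ke+1)}$ components. ∎

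**1.1.3.** Call a collection of points of $\operatorname{Mor}(X)$ *scattered* if no component contains two of its members. Each component has a point lying on no other component. Hence $\nu_X(d)$ is the largest size of a scattered collection of maps of degree $\le d$.

A continuous map sends irreducible sets to irreducible sets. So a collection is scattered as soon as its image under some continuous map is.

**1.1.4.** Throughout, $N$ denotes an odd square, $N\ge9$. Put
$$\kappa_N=\binom{N}{(N-1)/2}\ \ge\ \frac{2^N}{N+1}.$$

Consecutive odd squares have bounded ratio. Therefore $X$ has exponential growth if there is a constant $C$ with $\nu_X(CN)\ge\kappa_N$ for all large $N$.

### 1.2. Immersed curves on surfaces

**1.2.1.** We use the following standard fact [Ko, Theorem II.1.7]. Let $\mathcal X\to B$ be smooth and projective, and let $f:\mathbb P^1\to\mathcal X_b$ satisfy $H^1(f^*T_{\mathcal X_b})=0$. Then the relative scheme of morphisms is smooth over $B$ at $f$, of relative dimension $h^0(f^*T_{\mathcal X_b})$.

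**Lemma 1.2.2.** *Let $S$ be a smooth projective surface, and let $f:\mathbb P^1\to S$ be an immersion with $e:=-K_S\cdot f\ge1$.*

*(a) The map $f$ is birational onto its image.*

*(b) We have $H^1(f^*T_S)=0$, and $\operatorname{Mor}(S)$ is smooth of dimension $e+2$ at $f$.*

*(c) If $e\ge3$, then $f$ is very free.*

*(d) If $e=1$, then the $PGL_2$-orbit of $f$ is open in $\operatorname{Mor}(S)$.*

*Proof.* The map from $\mathbb P^1$ to the normalization of the image is an unramified map of rational curves, hence an isomorphism. This gives (a).

Points (b) and (c) follow from the exact sequence
$$0\to\mathcal O(2)\to f^*T_S\to\mathcal O(e-2)\to0.$$

In (d), the orbit is locally closed, and it has dimension $3$ by (a). By (b), the scheme $\operatorname{Mor}(S)$ is smooth of dimension $3$ along it. ∎

## 2. The main theorems

Here we state the results and carry out the one reduction that links them.

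### 2.1. Free curves

**2.1.1.** The following theorem underlies all our examples. It is proved in Sect. 3.

**Theorem 2.1.2.** *There exist a smooth projective rational surface $S$ of Picard rank $11$ and, for each odd square $N\ge9$, a nef curve class $\alpha_N$ with the following properties.*

*(a) For every divisor $L$, the number $L\cdot\alpha_N$ is an affine-linear function of $N$. Moreover, $-K_S\cdot\alpha_N=(3N+1)/2$.*

*(b) The scheme $\operatorname{Mor}(S,\alpha_N)$ has at least $\kappa_N$ components whose general member is a very free immersion.*

**Corollary 2.1.3.** *The surface $S$ has exponential growth. For every $n\ge2$, statement (Free) fails on $S\times\mathbb P^{n-2}$, for every choice of $L$.*

*Proof.* The first claim follows from Sect. 1.1.4.

The maps of class $(\alpha_N,0)$ form the scheme $\operatorname{Mor}(S,\alpha_N)\times\mathbb P^{n-2}$, so $h(\alpha_N,0)\ge\kappa_N$. On the other hand, $P(L\cdot(\alpha_N,0))$ is a polynomial in $N$ for every polynomial $P$. ∎

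### 2.2. Fano varieties

**2.2.1.** We give two counterexamples to (Fano). The first has the smallest possible dimension, and the second the smallest possible Picard rank.

**Theorem 2.2.2.** *For every $n\ge4$ there is a smooth Fano variety of dimension $n$ with exponential growth.*

This is proved in Sect. 4.

**Theorem 2.2.3.** *There is a constant $c$ with the following property. Whenever $n/2+c\le k\le n$, some smooth hypersurface of degree $k$ in $\mathbb P^n$ has exponential growth. This remains true if one counts only the components whose general member is a closed embedding.*

These hypersurfaces are Fano of Picard rank one, and every index $n+1-k\ge1$ occurs among them.

### 2.3. Reduction of Theorem 2.2.3 to a transfer statement

**2.3.1.** The passage from $S$ to a hypersurface uses nothing special about $S$. It rests on the next theorem, which is proved in Sect. 5.

**Theorem 2.3.2.** *Let $Z\subset\mathbb P^m$ be a closed subscheme cut out by $r$ quadrics. Suppose that*
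$$n\ge2m+9,\qquad k\ge n/2+m+3r+3. \tag{2.1}$$
*Then there is a smooth hypersurface $X\subset\mathbb P^n$ of degree $k$ such that, for every $d\ge k$, the scheme $\operatorname{Mor}_d(X)$ has an open subscheme $\mathcal U_d$ with the following properties.*

*(a) All points of $\mathcal U_d$ are closed embeddings.*

*(b) The scheme $\mathcal U_d$ is isomorphic to an open subscheme of a vector bundle over $\operatorname{Mor}_d(Z)$, and this open subscheme meets every fibre.*

**2.3.3.** Let us deduce Theorem 2.2.3. After a Veronese embedding, we may assume that the surface of Theorem 2.1.2 is cut out by $r$ quadrics in some $\mathbb P^m$. Set $c=m+3r+5$.

If $n/2+c\le k\le n$, then $n\ge2c$, so (2.1) holds. Let $X$ be the hypersurface attached to $Z=S$.

**2.3.4.** By property (b), the components of $\mathcal U_d$ correspond bijectively to those of $\operatorname{Mor}_d(S)$. Since $\mathcal U_d$ is open, their closures are distinct components of $\operatorname{Mor}_d(X)$.

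Let $d_N$ be the degree of $\alpha_N$ in $\mathbb P^m$. By Theorem 2.1.2(a), we have $d_N=O(N)$. Also $d_N\to\infty$, because $-K_S\cdot\alpha_N\to\infty$.

So for large $N$, the scheme $\operatorname{Mor}_{d_N}(X)$ has at least $\kappa_N$ components whose general member is a closed embedding. We conclude by Sect. 1.1.4.

∎ [Theorem 2.2.3]

## 3. Proof of Theorem 2.1.2: curves over Lattès maps

We now make Sects. 0.1.2 and 0.1.3 precise. The construction is set up with several reducible fibres, since Sect. 4 needs three of them.

### 3.1. Lattès maps

**3.1.1.** Fix an elliptic curve $E$, and let $\wp:E\to\mathbb P^1$ be the quotient by $\pm1$. Choose the coordinate on $\mathbb P^1$ so that the four branch points $e_1,\dots,e_4$ are finite.

Multiplication by the odd integer $\sqrt N$ on $E$ descends to a map
$$\phi=\phi_N:\mathbb P^1\to\mathbb P^1$$
of degree $N$.

**Lemma 3.1.2.**

*(a) The map $\phi$ is unramified outside the fibres over $e_1,\dots,e_4$. The fibre over $e_i$ consists of the simple point $e_i$ and $(N-1)/2$ double points.*

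*(b) If $\gamma\in PGL_2$ and $\phi\circ\gamma=\phi$, then $\gamma=1$.*

*Proof.* Multiplication by $\sqrt N$ is étale, and $\wp$ has ramification index $2$ exactly on $E[2]$. So the index of $\phi$ at $\wp(z)$ is $2$ if $\sqrt N z\in E[2]$ and $z\notin E[2]$, and it is $1$ otherwise. Since $\sqrt N$ is odd, it acts as the identity on $E[2]$. This proves (a).

In (b), the map $\gamma$ preserves fibres and ramification indices. It therefore fixes the four points $e_i$, and so it is the identity. ∎

**3.1.3.** Thus $\phi$ has $2N-2$ critical points. Let $R\in P_{2N-2}$ be a form with a simple zero at each of them.

### 3.2. The surfaces and the curves

**3.2.1.** Let $(x,y)$ be coordinates on $\mathbb P^1\times\mathbb P^1$. Let $A\subset\mathbb C\setminus\{e_1,\dots,e_4\}$ be a finite set. We define $S_A$ by blowing up the following points:

- the four points $p_i=(e_i,\infty)$;
- the four points $p_i'$ at which the exceptional curve over $p_i$ meets the strict transform of $\{x=e_i\}$;
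- the points $(a,0)$ for $a\in A$.

**3.2.2.** Let $H_x,H_y$ be the pullbacks of $\mathcal O(1)$ from the two factors. Let $\mathcal E_i,\mathcal E_i',\mathcal E_a$ be the total transforms of the exceptional curves. These $10+|A|$ classes form a basis of $\operatorname{Pic}(S_A)$, and
$$-K_{S_A}=2H_x+2H_y-\sum_i(\mathcal E_i+\mathcal E_i')-\sum_{a\in A}\mathcal E_a. \tag{3.1}$$

**3.2.3.** Let $Q\in P_{2N-2}$ be coprime to $R$. Consider the map
$$(\phi,\,Q/R):\mathbb P^1\to\mathbb P^1\times\mathbb P^1,$$
and let $f_Q:\mathbb P^1\to S_A$ be its lift. Set
$$I(Q)=\{t\in\phi^{-1}(A): Q(t)=0\}.$$

By Lemma 3.1.2(b), for $\gamma\in PGL_2$ we have
$$f_{Q'}=f_Q\circ\gamma\quad\Longrightarrow\quad\gamma=1\ \text{ and }\ Q'=Q. \tag{3.2}$$

**Proposition 3.2.4.** *The map $(\phi,Q/R)$ is an immersion, and hence so is $f_Q$. We have*
$$H_x\cdot f_Q=N,\qquad H_y\cdot f_Q=2N-2,$$
$$\mathcal E_i\cdot f_Q=\mathcal E_i'\cdot f_Q=\frac{N-1}2,\qquad \mathcal E_a\cdot f_Q=|I(Q)\cap\phi^{-1}(a)|.$$
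*Consequently $-K_{S_A}\cdot f_Q=2N-|I(Q)|$.*

*Proof.* The function $Q/R$ has a simple pole at each critical point of $\phi$, and no other poles. So it has degree $2N-2$, and it is unramified wherever $\phi$ is ramified. This proves the first claim and the first two formulas.

The degree of the total transform of an exceptional curve is the length of the preimage of the corresponding centre. We compute these preimages.

The points mapping to $p_i$ are the $(N-1)/2$ critical points over $e_i$. At such a point, $\xi=x-e_i$ vanishes to order $2$ and $\eta=1/y$ to order $1$. The ideal of $p_i$ is $(\xi,\eta)$, and the ideal of $p_i'$ is $(\xi/\eta,\eta)$. Both pull back to the maximal ideal of the point.

The points mapping to $(a,0)$ are those of $I(Q)\cap\phi^{-1}(a)$. At each of them $x-a$ vanishes to order $1$, so the preimage is reduced.

Finally, (3.1) gives
$$-K_{S_A}\cdot f_Q=2N+2(2N-2)-4(N-1)-|I(Q)|=2N-|I(Q)|.$$
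∎

### 3.3. One component for each subset

**3.3.1.** Take $A=\{a\}$ and $S=S_A$. This surface has Picard rank $11$ and does not depend on $N$.

The fibre $\phi^{-1}(a)$ consists of $N$ points, none of them critical. For a subset $J\subset\phi^{-1}(a)$ with $|J|=(N-1)/2$, put
$$V_J=\{Q\in P_{2N-2}:\ Q\text{ is coprime to }R,\ I(Q)=J\}.$$
This is a non-empty open subset of the vector space of forms vanishing on $J$. So it is irreducible of dimension $2N-1-|J|$.

**3.3.2.** By Proposition 3.2.4, all the maps $f_Q$ with $Q\in V_J$ have the same class $\alpha_N$, which does not depend on $J$. This class satisfies point (a) of the theorem.

By Lemma 1.2.2(c), these maps are very free. In particular, $\alpha_N$ is nef.

**3.3.3.** The computation of the preimages of the centres is uniform in $Q\in V_J$. On $\mathbb P^1\times V_J$, the ideal of each successive centre pulls back to the ideal of a divisor of the form $(\text{finite set})\times V_J$.

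By the universal property of blowing up, the $f_Q$ form an algebraic family. We obtain a morphism
$$PGL_2\times V_J\to\operatorname{Mor}(S,\alpha_N),\qquad(\gamma,Q)\mapsto f_Q\circ\gamma.$$
Let $M_J$ be its image.

**3.3.4.** By (3.2), this morphism is injective. So $M_J$ is an irreducible constructible set of dimension
$$3+(2N-1-|J|)=-K_S\cdot\alpha_N+2.$$

By Lemma 1.2.2(b), this is the dimension of $\operatorname{Mor}(S)$ at every point of $M_J$. Hence the closure $\overline M_J$ is a component. Its general member is a very free immersion.

**3.3.5.** Again by (3.2), the sets $M_J$ are pairwise disjoint. Two dense constructible subsets of an irreducible variety always meet, so the components $\overline M_J$ are pairwise distinct. There are $\kappa_N$ choices of $J$.

∎ [Theorem 2.1.2]

*Remark 3.3.6.* The surface $S$ is of log Calabi–Yau type. Let $D_0,D_\infty,F_i,G_i$ be the strict transforms of $\{y=0\}$, $\{y=\infty\}$, $\{x=e_i\}$ and the exceptional curve over $p_i$. Then (3.1) gives
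$$-K_S\sim_{\mathbb Q}D_0+D_\infty+\tfrac12\sum_i(F_i+G_i),$$
and the support of this divisor has simple normal crossings.

## 4. Proof of Theorem 2.2.2: the fourfold

If $X$ is Fano with exponential growth, then so is $X\times\mathbb P^{n-4}$. It therefore suffices to construct a fourfold.

We first find a surface with exponential growth that is a smooth divisor in $\mathbb P^1\times\mathbb P^2$. We then take it as the discriminant of a conic bundle.

### 4.1. Making the curves rigid

**4.1.1.** Call a map $f$ from $\mathbb P^1$ to a smooth projective surface *rigid* if it is an immersion with $-K\cdot f=1$.

By Lemma 1.2.2(d), rigid maps with pairwise distinct images lie in pairwise disjoint open subsets of the space of maps. They therefore form a scattered collection.

**Lemma 4.1.2.** *There is a surface $S'$, obtained from $\mathbb P^2$ by $13$ successive blow-ups of points, with the following property. For every $N$, it carries $\kappa_N$ rigid maps with pairwise distinct images, whose degree with respect to any fixed line bundle is $O(N)$.*

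*Proof.* Take $A=\{a_1,a_2,a_3\}$. For each $N$, fix a subset $J_0\subset\phi^{-1}\{a_2,a_3\}$ with $3(N-1)/2$ elements.

For $J\subset\phi^{-1}(a_1)$ with $|J|=(N-1)/2$, let $Q_J\in P_{2N-2}$ be a form with divisor $J\cup J_0$. It is coprime to $R$. By Proposition 3.2.4, the map $f_{Q_J}$ is an immersion of anticanonical degree $2$.

By Lemma 1.2.2(a), only finitely many points of $\mathbb P^1$ have the same image under $(\phi,Q_J/R)$ as some other point. This finite set does not change when $Q_J$ is rescaled. As $N$ and $J$ vary, the images of these sets under $\phi_N$ form a countable set. Choose $a_4\in\mathbb C$ outside it and outside $A\cup\{e_1,\dots,e_4\}$.

Let $S'$ be the blow-up of $S_A$ at $(a_4,1)$. It is obtained from $\mathbb P^1\times\mathbb P^1$ by $12$ blow-ups. The blow-up of $\mathbb P^1\times\mathbb P^1$ at one point is the blow-up of $\mathbb P^2$ at two, so $S'$ is obtained from $\mathbb P^2$ by $13$ blow-ups.

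Given $N$, choose $t_0\in\phi^{-1}(a_4)$. Rescale each $Q_J$ so that $Q_J/R$ takes the value $1$ at $t_0$. The preimage of $(a_4,1)$ under $f_{Q_J}$ is then the reduced point $t_0$. So the lift of $f_{Q_J}$ to $S'$ is rigid, and its class is affine-linear in $N$.

Two birational parametrizations of one curve differ by an element of $PGL_2$. Hence the images are distinct, by (3.2). ∎

### 4.2. Moving the points to general position

**Proposition 4.2.1.** *There is a smooth divisor $Z\subset\mathbb P^1\times\mathbb P^2$ of bidegree $(1,4)$ with exponential growth.*

The proof occupies Sects. 4.2.2–4.2.5.

**4.2.2.** We recall the universal iterated blow-up of the plane [Kl]. Put $B_0=\mathrm{pt}$ and $\mathcal S_0=\mathbb P^2$. Inductively, put $B_{i+1}=\mathcal S_i$, and let $\mathcal S_{i+1}$ be the blow-up of the diagonal in $\mathcal S_i\times_{B_i}\mathcal S_i$.

Write $\mathcal S\to B$ for the thirteenth stage. It is a smooth projective family of surfaces over an irreducible base, and $S'$ is one of its fibres. The configurations of $13$ distinct points of $\mathbb P^2$ form a dense open subset of $B$.

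Fix a relatively ample line bundle on $\mathcal S$. Choose $C$ so that the maps of Lemma 4.1.2 have degree at most $CN$.

**4.2.3.** The rigid maps of degree at most $CN$ form an open subscheme of the relative scheme of morphisms. It is smooth over $B$, by Sect. 1.2.1 and Lemma 1.2.2(b).

Consider its $\kappa_N$-th fibre power over $B$. In it, the tuples with pairwise distinct images form an open subset. Indeed, the condition $f(t)\notin f'(\mathbb P^1)$ is open in $(f,f',t)$, and forgetting $t$ is an open map.

This open subset is smooth over $B$, and it is non-empty by Lemma 4.1.2. So its image $B^{(N)}\subset B$ is open and dense.

**4.2.4.** Let $B^\circ\subset B$ be the set of configurations of $13$ distinct points such that the quartics through them form a pencil with $16$ distinct base points. This set is open.

To see that it is non-empty, take two quartics meeting transversally. By Max Noether's theorem, every quartic through their $16$ common points lies in the pencil they span. So these points impose $15-2=13$ conditions on quartics, and some $13$ of them impose independent conditions.

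**4.2.5.** Since $\mathbb C$ is uncountable, we can choose
$$b\in B^\circ\cap\bigcap_N B^{(N)}.$$

Let $Z\subset\mathbb P^1\times\mathbb P^2$ be the total space of the corresponding pencil. It is a smooth divisor of bidegree $(1,4)$, isomorphic to the blow-up of the $16$ base points. So there is a morphism $\rho:Z\to\mathcal S_b$ that blows up three points.

For each $N$, lift the $\kappa_N$ rigid maps from $\mathcal S_b$ to $Z$. The lifts are scattered, by Sects. 4.1.1 and 1.1.3.

The surface $Z$ has an ample class of the form $\rho^*L-\mathcal E$, where $L$ is ample on $\mathcal S_b$ and $\mathcal E$ is the exceptional divisor. The lifts are not contained in $\mathcal E$, so their degree is $O(N)$. We conclude by Sect. 1.1.4.

∎ [Proposition 4.2.1]

### 4.3. The conic bundle

**4.3.1.** Put $W=\mathbb P^1\times\mathbb P^2$, $L_1=\mathcal O(1,2)$ and $L_2=\mathcal O(0,2)$. Let $s\in H^0(L_1\otimes L_2)$ be the equation of $Z$.

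Let $\Pi\to W$ be the bundle of lines in $L_1\oplus L_2\oplus\mathcal O$, and let $H=\mathcal O_\Pi(1)$. We write line bundles additively and omit pullbacks from $W$. The homogeneous coordinates on $\Pi$ are sections
$$u\in H^0(H+L_1),\qquad v\in H^0(H+L_2),\qquad w\in H^0(H).$$
Define
$$X=\{uv=sw^2\}\subset\Pi.$$

**Lemma 4.3.2.** *The variety $X$ is a smooth Fano fourfold.*

*Proof.* Where $u\ne0$ or $v\ne0$, the equation can be solved for the other of these two variables. Where $u=v=0$, we have $w\ne0$ and $s=0$, and $ds\ne0$ because $Z$ is smooth. So $X$ is smooth.

We have $-K_\Pi=3H+L_1+L_2-K_W$, and $X$ has class $2H+L_1+L_2$. By adjunction, $-K_X$ is the restriction of
$$H-K_W=(H+L_1)+\mathcal O(1,1).$$

The bundle $H+L_1$ is generated by $u$, $v\cdot H^0(\mathcal O(1,0))$ and $w\cdot H^0(\mathcal O(1,2))$. So $H-K_W$ is globally generated. It has positive degree on curves in the fibres of $\Pi\to W$ because of the first summand, and on all other curves because of the second. Hence it is ample. ∎

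**4.3.3.** The divisor of $s$ on $X$ is $D_1+D_2$, where
$$D_1=\{s=u=0\},\qquad D_2=\{s=v=0\}.$$
These two divisors meet only where $w\ne0$, and there $D_2$ has the equation $v=0$.

Let $\psi:\mathbb P^1\to Z$ be any map, and put $h=L_1\cdot\psi+1$. Choose non-zero sections
$$v_0\in H^0(\psi^*L_2\otimes\mathcal O(h)),\qquad w_0\in H^0(\mathcal O(h))$$
without common zeros. Then $(0:v_0:w_0)$ defines a lift $\tilde\psi:\mathbb P^1\to D_1$ with $H\cdot\tilde\psi=h$.

We have $D_2\cdot\tilde\psi=L_2\cdot\psi+h$. Therefore
$$D_1\cdot\tilde\psi=L_1\cdot\psi-h=-1,\qquad -K_X\cdot\tilde\psi=(L_1-K_W)\cdot\psi+1. \tag{4.1}$$

**4.3.4.** The maps $f$ with $D_1\cdot f=-1$ form an open and closed subset of $\operatorname{Mor}(X)$. Each of them has its image in $D_1$. So projection to $W$ defines a continuous map from this subset to $\operatorname{Mor}(Z)$, which sends $\tilde\psi$ to $\psi$.

By Sect. 1.1.3, the lifts of a scattered collection are scattered. By (4.1), their degree is bounded linearly in terms of the degree on $Z$. Since $Z$ has exponential growth, so does $X$.

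∎ [Theorem 2.2.2]

## 5. Proof of Theorem 2.3.2: from many equations to one

Let $Y$ be a cone over $Z$, with equations $g_j$. We take for $X$ a hypersurface $\sum_jA_jg_j=0$. The coefficients $A_j$ are chosen to have no relations of low degree along a general curve in $Y$. Near such a curve, the single equation of $X$ then implies all the equations of $Y$.

### 5.1. A lemma on binary forms

**Lemma 5.1.1.** *Let $V\subset P_D$ be a subspace, and suppose that $\dim V\le e\le D$. Then for all but finitely many $c\in\mathbb C$ we have*
$$V\cap(\sigma+c\tau)^eP_{D-e}=0.$$

*Proof.* Set $\tau=1$. The Wronskian of a basis of $V$ is a non-zero polynomial in $\sigma$. If it does not vanish at $-c$, then no non-zero element of $V$ vanishes at $-c$ to order $\dim V$ or more. ∎

### 5.2. The hypersurface

**5.2.1.** Put
$$a=\Big\lfloor\frac{n+1}2\Big\rfloor-m-3,\qquad b=\Big\lceil\frac{n+1}2\Big\rceil.$$
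The inequalities (2.1) give
$$a\ge2,\qquad m+3\le b-a\le m+4,\qquad 2(b-a)+3r\le k+1,\qquad b+2r\le k-1. \tag{5.1}$$

We name the $n+1$ coordinates of $\mathbb P^n$ as follows:
$$z_0,\dots,z_m,\quad u,\ v,\quad x_1,\dots,x_a,\quad y_1,\dots,y_b.$$

**5.2.2.** Let $q_1(z),\dots,q_r(z)$ be the quadrics defining $Z$. Set
$$(g_1,\dots,g_{b+r})=(y_1,\dots,y_b,q_1,\dots,q_r),\qquad \delta_j=\deg g_j\in\{1,2\}.$$
Let $\mathfrak a$ be the ideal generated by the $g_j$, and let $Y\subset\mathbb P^n$ be the subscheme it defines.

**5.2.3.** We choose numbers $c_j$, for $a<j\le b+r$, so that
$$\text{the sum of the subspaces }\ (\sigma+c_j\tau)^{k-\delta_j}P_{\delta_j}\subset P_k\ \text{ is direct.} \tag{5.2}$$

This can be done one index at a time, by Lemma 5.1.1. Indeed, the dimensions $\delta_j+1$ add up to $2(b-a)+3r\le k+1$. So at step $j$, the sum of the earlier subspaces has dimension at most $k-\delta_j$.

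**5.2.4.** Define linear forms $\ell_1,\dots,\ell_{b+r}$ by
$$\ell_j=\begin{cases}x_j,&1\le j\le a,\\ u+c_jv+z_{j-a-1},&a<j\le a+m+1,\\ u+c_jv,&a+m+1<j\le b+r.\end{cases}$$

The $c_j$ are distinct by (5.2), and $b\ge a+m+3$. Hence $\ell_1,\dots,\ell_b$ span all linear forms in $z,u,v,x$. In particular, they have no common zero on $Y$.

**5.2.5.** Let $G$ be a general form of degree $k$ in $\mathfrak a^2$. Put
$$F=\sum_{j=1}^{b+r}\ell_j^{\,k-\delta_j}g_j+G,\qquad X=\{F=0\}.$$

**Lemma 5.2.6.** *The hypersurface $X$ is smooth.*

*Proof.* Consider the linear system spanned by $F-G$ and the forms of degree $k$ in $\mathfrak a^2$. Since $k\ge4$, its base locus is $Y$ as a set. By Bertini's theorem, $X$ is smooth away from $Y$.

At a point of $Y$ we have $dG=0$, so $\partial F/\partial y_j=\ell_j^{k-1}$ for $j\le b$. By Sect. 5.2.4, these derivatives do not all vanish. ∎

### 5.3. Curves that cannot leave the cone

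**5.3.1.** Write $F=\sum_jA_jg_j$, where $A_j$ has degree $k-\delta_j$ and $A_j\equiv\ell_j^{k-\delta_j}$ modulo $\mathfrak a$.

Fix $d\ge k$. For a tuple $f\in P_d^{n+1}$, consider the linear map
$$\mu_f:\bigoplus_jP_{\delta_jd}\to P_{kd},\qquad(h_j)\mapsto\sum_jA_j(f)\,h_j.$$
Let $\Omega\subset\operatorname{Mor}_d(\mathbb P^n)$ be the open subset on which $\mu_f$ is injective.

**Lemma 5.3.2.** *We have an equality of schemes*
$$\Omega\cap\operatorname{Mor}_d(X)=\Omega\cap\operatorname{Mor}_d(Y).$$

*Proof.* The right-hand side is the zero scheme of the vector $(g_j(f))_j$. The left-hand side is the zero scheme of
$$F(f)=\mu_f\big((g_j(f))_j\big).$$
Locally on $\Omega$, the matrix $\mu_f$ has a left inverse. So the two ideals coincide. ∎

**5.3.3.** Let $\mathcal V_d\subset\operatorname{Mor}_d(Y)$ be the open subscheme on which the forms $z_0(f),\dots,z_m(f)$ have no common zero.

The coordinates $u,v,x_1,\dots,x_a$ do not occur in the equations of $Y$. So forgetting them makes $\mathcal V_d$ a vector bundle over $\operatorname{Mor}_d(Z)$, with fibre $P_d^{a+2}$.

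**Proposition 5.3.4.** *The open set $\Omega$ meets every fibre of $\mathcal V_d\to\operatorname{Mor}_d(Z)$.*

We first finish the proof of the theorem, and then prove the proposition in Sect. 5.4.

**5.3.5.** The closed embeddings form an open subset of $\mathcal V_d$. This subset also meets every fibre, because for general forms $u,v,x_1,x_2$ the map $(u:v:x_1:x_2)$ is already a closed embedding of $\mathbb P^1$ in $\mathbb P^3$.

Let $\mathcal U_d$ be the set of closed embeddings in $\Omega\cap\mathcal V_d$. The fibres of $\mathcal V_d$ are irreducible, so $\mathcal U_d$ meets each of them. By Lemma 5.3.2, it is an open subscheme of $\operatorname{Mor}_d(X)$.

∎ [Theorem 2.3.2]

### 5.4. Proof of Proposition 5.3.4

**5.4.1.** Let $\psi\in P_d^{m+1}$ represent a point of $\operatorname{Mor}_d(Z)$. For forms $\xi_1,\dots,\xi_a\in P_d$ and a number $\epsilon$, consider the tuple
$$f_\epsilon:\qquad z=\epsilon\psi,\quad u=\sigma^d,\quad v=\tau^d,\quad x_j=\xi_j,\quad y=0.$$

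For $\epsilon\ne0$, this is a point of $\mathcal V_d$ over $\psi$. The matrix $\mu_{f_\epsilon}$ depends polynomially on $\epsilon$. So it suffices to choose the $\xi_j$ so that $\mu_{f_0}$ is injective.

All the $g_j$ vanish on $f_0$, so $A_j(f_0)=\ell_j(f_0)^{k-\delta_j}$. We must therefore make the sum of the following subspaces of $P_{kd}$ direct:
$$(\sigma^d+c_j\tau^d)^{k-\delta_j}P_{\delta_jd}\quad(j>a),\qquad\qquad\xi_j^{k-1}P_d\quad(j\le a).$$

**5.4.2.** We begin with the indices $j>a$. Suppose that
$$\sum_{j>a}(\sigma^d+c_j\tau^d)^{k-\delta_j}h_j=0,\qquad h_j\in P_{\delta_jd}.$$

Sorting monomials by the exponent of $\sigma$ modulo $d$, write
$$h_j=h_{j,0}(\sigma^d,\tau^d)+\sum_{i=1}^{d-1}\sigma^i\tau^{d-i}\,h_{j,i}(\sigma^d,\tau^d).$$
Here $h_{j,0}\in P_{\delta_j}$, and $h_{j,i}\in P_{\delta_j-1}$ for $i\ge1$. The relation splits accordingly into
$$\sum_{j>a}(\sigma+c_j\tau)^{k-\delta_j}h_{j,i}(\sigma,\tau)=0,\qquad 0\le i<d.$$

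For $i=0$, condition (5.2) gives $h_{j,0}=0$. For $i\ge1$, we multiply by $\sigma$ and apply (5.2) again. So all the $h_j$ vanish, and the sum over $j>a$ is direct.

**5.4.3.** We now add the subspaces with $j\le a$, one at a time. By (5.1) and the assumption $d\ge k$, the dimensions of all the subspaces add up to
$$(b+2r)d+(b+r)\le(k-1)d+d=kd.$$

The subspace being added has dimension $d+1$. So at each step, the sum already constructed has dimension less than $(k-1)d$.

By Lemma 5.1.1, for general $c$ this sum has zero intersection with $(\sigma+c\tau)^{(k-1)d}P_d$. We take $\xi_j=(\sigma+c\tau)^d$.

∎ [Proposition 5.3.4]

### 5.5. A complement: singularities

**5.5.1.** Theorem 2.3.2 transfers singularities as well as components. It thus gives a version of Murphy's law, in the sense of [Va], for smooth rational curves on Fano hypersurfaces.

**Corollary 5.5.2.** *Let $T$ be a scheme of finite type over $\mathbb C$, and let $t\in T$ be a closed point. There exist a smooth Fano hypersurface $X$, a closed embedding $f:\mathbb P^1\to X$, and a smooth morphism from a neighbourhood of $f$ in $\operatorname{Mor}(X)$ to $T$ that sends $f$ to $t$.*

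*Proof.* The statement is local on $T$, so we may assume that $T$ is projective. Embed $Z=T\times\mathbb P^1$ so that it is cut out by quadrics, and apply Theorem 2.3.2 with $k=n$ large.

The maps to $Z$ that have degree $0$ on the first factor and degree $e$ on the second form an open subscheme of $\operatorname{Mor}(Z)$. It is isomorphic to $T\times\operatorname{Mor}_e(\mathbb P^1)$, which is smooth over $T$.

Take $e$ so large that the maps over $t$ have degree $d\ge k$. Then choose $f\in\mathcal U_d$ lying over one of them. ∎

## References

[BLRT] R. Beheshti, B. Lehmann, E. Riedl and S. Tanimoto, *Moduli spaces of rational curves on Fano threefolds*, Adv. Math. **408** (2022), arXiv:2010.06795.

[BV] T. Browning and P. Vishe, *Rational curves on smooth hypersurfaces of low degree*, arXiv:1611.00553.

[BJ] A. Burke and E. Jovinelly, *Geometric Manin's conjecture for Fano 3-folds*, arXiv:2209.05517.

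[CD] C. Casagrande and S. Druel, *Locally unsplit families of rational curves of large anticanonical degree on Fano manifolds*, IMRN (2015).

[CSS] J.-L. Colliot-Thélène, A. Skorobogatov and P. Swinnerton-Dyer, *Double fibres and double covers: paucity of rational points*, Acta Arith. **79** (1997).

[Fu] W. Fulton, *Intersection theory*, 2nd ed., Springer (1998).

[Kl] S. Kleiman, *Multiple-point formulas I: Iteration*, Acta Math. **147** (1981).

[Ko] J. Kollár, *Rational curves on algebraic varieties*, Springer (1996).

[LT] B. Lehmann and S. Tanimoto, *Geometric Manin's conjecture and rational curves*, Compos. Math. **155** (2019), arXiv:1702.08508.

[Mi] J. Milnor, *On Lattès maps*, in: Dynamics on the Riemann sphere, EMS (2006).

[RY] E. Riedl and D. Yang, *Kontsevich spaces of rational curves on Fano hypersurfaces*, arXiv:1409.3802.

[Ta] S. Tanimoto, *An introduction to Geometric Manin's conjecture*, arXiv:2110.06660.

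[Te] D. Testa, *The irreducibility of the spaces of rational curves on del Pezzo surfaces*, J. Algebraic Geom. **18** (2009).

[Va] R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. **164** (2006), arXiv:math/0411469.
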